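\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{fullpage}

\numberwithin{equation}{section}

\def\C{{\mathbf C}}
\def\R{{\mathbf R}}
\def\Z{{\mathbf Z}}
\def\Q{{\mathbf Q}}
\def\A{{\mathbf A}}
\def\cS{{\mathcal S}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\PGSp}{PGSp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GO}{GO}
\DeclareMathOperator{\GSO}{GSO}
\DeclareMathOperator{\PGSO}{PGSO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\res}{res}
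\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Trans}{Trans}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Spin $L$-functions of arbitrary level]{The Spin $L$-function on $\GSp_8$, $\GSp_{10}$ and $\GSp_{12}$ for Hilbert--Siegel modular forms of arbitrary level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\le 6$, and let $\pi$ be the cuspidal representation of $\GSp_{2n}$ attached to a Hilbert--Siegel modular form whose weights exceed $n$. We prove that the completed Spin $L$-function $\Lambda(\pi,Spin,s)$ satisfies a functional equation and has finitely many poles, with no hypothesis on the level, the Fourier coefficients or the Arthur parameter. For tempered $\pi$ with trivial central character we determine the poles. On $\PGSp_{10}$ and $\PGSp_{12}$ the function is entire and its central value is nonnegative. On $\PGSp_8$ it is entire unless $\pi$ comes from $\PGSp_6$.
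\end{abstract}

\subjclass[2020]{Primary 11F66, 11F46; Secondary 11F70, 22E55}

\maketitle

\section{Introduction}
\subsection{Main theorems} In this paper we establish the basic analytic properties of the Spin $L$-function of Siegel modular forms of degree at most six and of any level. Our starting point is the theorem of Pollack \cite[Theorem 1.2]{Pol}. It gives the functional equation and finiteness of poles in degree three, for forms of level one and even scalar weight that have a nonzero maximal Fourier coefficient.

Throughout, $F$ is a totally real number field and $\A$ is its ring of adeles.

\begin{definition}\label{def} A cuspidal automorphic representation $\pi$ of $\GSp_{2n}(\A)$ is \emph{of discrete type} if its central character $\omega$ has finite order and $\pi_v$ is in the discrete series for every real place $v$. We write $w_v=(w_{v,1}>\dots>w_{v,n}>0)\in\Z^n$ for the infinitesimal character of $\pi_v$.
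\end{definition}

The main examples come from holomorphic Hilbert--Siegel cusp forms of any level with weights $k_{v,1}\ge\dots\ge k_{v,n}\ge n+1$. For these, $w_{v,i}=k_{v,i}-i$.

When $\pi_v$ is unramified, with Satake parameter $c(\pi_v)\in\GSpin_{2n+1}(\C)$, one sets $L(\pi_v,Spin,s)=\det(1-q_v^{-s}Spin(c(\pi_v)))^{-1}$, an Euler factor of degree $2^n$. At a real place the Langlands parameter of $\pi_v$ gives
\begin{equation}\label{gamma}
L(\pi_v,Spin,s)=\prod_{\eta\in\{\pm1\}^n/\pm1}\Gamma_\C\left(s+\tfrac12|\eta\cdot w_v|\right),\qquad \Gamma_\C(s)=2(2\pi)^{-s}\Gamma(s).
\end{equation}

\begin{theorem}\label{MainThm} Suppose $n\le 6$ and $\pi$ is a cuspidal representation of $\GSp_{2n}(\A)$ of discrete type. There are factors $L(\pi_v,Spin,s)$ and $L(\pi_v^\vee,Spin,s)$ at the ramified finite places, each the reciprocal of a polynomial in $q_v^{-s}$ with constant term $1$, with the following property. The product over all places
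\[\Lambda(\pi,Spin,s)=\prod_v L(\pi_v,Spin,s)\]
continues meromorphically to $\C$, has finitely many poles, and satisfies
\[\Lambda(\pi,Spin,s)=\varepsilon(s)\Lambda(\pi^\vee,Spin,1-s),\]
where $\varepsilon(s)$ has the form $ab^s$ with $a\ne0$ and $b>0$. If $F=\Q$ and $\pi$ has level one, then $\varepsilon(s)=\prod_{\eta\in\{\pm1\}^n/\pm1} i^{|\eta\cdot w_\infty|+1}$.
\end{theorem}

For $n=3$ and scalar weight $2r$, the shifts in (\ref{gamma}) are $r-2$, $r-1$, $r$, $3r-3$, and the sign in level one is $+1$. So Theorem \ref{MainThm} contains Pollack's theorem.

Let $\psi=\boxplus_i\tau_i[d_i]$ be the Arthur parameter of the restriction of $\pi$ to $\Sp_{2n}$. We call $\pi$ \emph{tempered} if every $d_i$ is $1$. This is equivalent to the temperedness of $\pi_v$ at one unramified place, by (A4) below. It is automatic if $k_{v,1}>\dots>k_{v,n}>n+1$ for some $v$. For tempered $\pi$ our ramified factors have no poles in $\re(s)>0$, and this property and the functional equation determine $\Lambda(\pi,Spin,s)$ uniquely (Lemma \ref{unique}).

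\begin{theorem}\label{PoleThm} Suppose $\pi$ is of discrete type, is tempered, and has trivial central character.
\begin{enumerate}
\item If $n=5$ or $6$, then $\Lambda(\pi,Spin,s)$ is entire.
\item If $n=4$, then $\Lambda(\pi,Spin,s)$ is holomorphic except for at most simple poles at $s=0$ and $s=1$. These poles occur if and only if there is a globally generic cuspidal representation $\pi'$ of $\PGSp_6(\A)$ such that, for almost all $v$,
\[Spin(c(\pi_v))=1\oplus Std(c(\pi'_v))\oplus Spin(c(\pi'_v)).\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{PosThm} Under the hypotheses of Theorem \ref{PoleThm}, if $n=5$ or $6$, then $\Lambda(\pi,Spin,\tfrac12)\ge0$.
\end{theorem}

The last inequality is the one predicted by the Riemann hypothesis for these $L$-functions.

One expects Theorem \ref{MainThm} to hold for every $n$ and every cuspidal $\pi$, and we do not prove this. Our method stops at $n=6$ because $D_7$ is the largest Levi subgroup of type $D$ in an exceptional group. We also do not treat weights $k_{v,n}\le n$, and we do not identify the ramified factors with Artin factors.

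\subsection{The Spin $L$-function} In degree two the functional equation is due to Andrianov \cite{And}. In degree three and level one, B\"ocherer and Das \cite{BD} showed that Pollack's hypothesis on Fourier coefficients always holds. Chenevier and Gan \cite{CG} then used triality to construct a Spin lifting to $\GL_8$, and obtained the functional equation and the exact poles for all level one forms with $k_3\ge4$.

In higher degree, Bump and Ginzburg \cite{BG} gave integral representations on $\GSp_8$ and $\GSp_{10}$ for globally generic forms, a class that contains no holomorphic form. Kret and Shin \cite{KrS} proved meromorphic continuation in every degree by potential automorphy. Their hypotheses include a Steinberg component and that the numbers $\eta\cdot w_v$ be distinct, and the latter fails for every scalar weight once $n\ge4$. Ta\"ibi \cite{Tai} constructed the $\GSpin$-valued Galois representations in level one.

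We replace $\pi$ by a generic object with the same Satake parameters, lift it to $\GSO_{2n+2}$, and apply the Langlands--Shahidi method \cite{Lan, Sha} in exceptional groups. For tempered $\pi$ the first step follows from Xu's global $L$-packets \cite{Xu4}. For nontempered $\pi$, Arthur's theorem and the central character determine $c(\pi_v)$ only up to a sign at each place, and we need the stable trace formula to control these signs. The lift to $\GSO_{2n+2}$ is the device used for $n=3$ in \cite{GS} and \cite{CG}. The idea of excluding poles through the unitary dual is that of Kim and Shahidi \cite{KiS}, and the proof of Theorem \ref{PosThm} adapts the method of Lapid and Rallis \cite{LR} to $E_7$ and $E_8$.

As in \cite{CG}, we rely on Arthur's classification \cite{Art} and on Xu's work. For the results that were left as hypotheses in \cite{Art}, see \cite{AGIKMS} and \cite{HD}.

\subsection{Layout of paper} In section \ref{sec:local} we show that the Arthur packets we meet support only one stable character. In section \ref{sec:support} we deduce, for every $n$, that $\pi$ has the Satake parameters of a generic cuspidal representation of a Levi subgroup. Theorems \ref{MainThm}, \ref{PoleThm} and \ref{PosThm} are proved in sections \ref{sec:FE}, \ref{sec:poles} and \ref{sec:center}.

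\section{Stable characters on Arthur packets}\label{sec:local}
In this section we recall Arthur's classification and prove the local results needed for the trace formula argument.

\subsection{Arthur's classification} Let $\mathcal C$ be the class of products $H=H_1\times\dots\times H_q$, where $H_1$ is symplectic (possibly trivial) and the other factors are quasi-split special even orthogonal groups. Let $\wt H$ be the group of tuples of proper similitudes with a common multiplier. Representations of $H(F_v)$ are always taken up to the outer automorphisms of the orthogonal factors.

A discrete parameter $\psi$ for $H$ consists of a formal sum $\boxplus\tau_i[d_i]$ for each factor, where $\tau_i$ is a self-dual cuspidal representation of $\GL_{N_i}(\A)$. The representation $\tau_i$ is orthogonal if $d_i$ is odd and symplectic if $d_i$ is even. Let $\cS_\psi$ be the component group of $\psi$ modulo the center, and $s_\psi\in\cS_\psi$ the image of $-1\in\SL_2(\C)$. Each $x\in\cS_\psi$ determines an elliptic endoscopic group $H'\in\mathcal C$ and a parameter $\psi'$ for $H'$.

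We call $\psi$ \emph{regular} if, at each real place, its infinitesimal character has distinct integer eigenvalues on the sum of the standard representations. The $\tau_i$ are then distinct. The parameter of a representation of discrete type is regular, with eigenvalues $0,\pm w_{v,i}$. For regular $\psi$ we use the following facts.

\begin{itemize}
\item[(A1)] The $\psi$-part of the discrete spectrum is the sum of the $\sigma\in\otimes'_v\Pi_{\psi_v}$ with $\langle\cdot,\sigma\rangle=\epsilon_\psi$, each taken $m_\psi$ times \cite[Theorem 1.5.2]{Art}. Here $m_\psi=1$ for a symplectic group, and $m_\psi=2$ for an orthogonal group with all $N_id_i$ even. The character $\epsilon_\psi$ is trivial if the $d_i$ have constant parity in each factor.
\item[(A2)] The packet $\Pi_{\psi_v}$ is a finite set without multiplicities \cite{Mo2, AMR}. The character
\[\Theta_{\psi_v,x}=\sum_{\sigma\in\Pi_{\psi_v}}\langle xs_\psi,\sigma\rangle\,\sigma\]
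is stable when $x=1$, and in general is the transfer of $\Theta_{\psi'_v,1}$ \cite[Theorem 2.2.1]{Art}.
\item[(A3)] Let $\phi_{\psi_v}$ be the Langlands parameter attached to $\psi_v$. Then $\Pi_{\psi_v}$ contains the $L$-packet $\Pi_{\phi_{\psi_v}}$, on which the pairing is pulled back from $\cS_{\phi_{\psi_v}}$ \cite[Proposition 7.4.1]{Art}.
\item[(A4)] A twist of each $\tau_i$ is regular algebraic and essentially self-dual. Hence $\tau_i$ is tempered at every place and has associated $\ell$-adic Galois representations; see \cite[Lemme 4.9]{Clo}, \cite{Car} and \cite[Theorem 2.1.1]{BLGGT}.
\end{itemize}

\begin{proposition}\label{minimal} Suppose $\psi$ is regular and $v$ is any place. Every stable linear combination of the members of $\Pi_{\psi_v}$ is a multiple of $\Theta_{\psi_v,1}$.
\end{proposition}

A stable character of a product is stable in each variable, so we may treat one factor of $H$ at a time.

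\subsection{The finite places} If a Langlands parameter is $\phi=\oplus\,\phi_j|\cdot|^{a_j}$ with $\phi_j$ bounded and $a_j$ real, put $e(\phi)=\sum a_j^2\dim\phi_j$. For an irreducible representation, let $e$ denote this quantity for its parameter. In a standard module, every constituent other than the Langlands quotient has strictly smaller $e$ \cite[XI.2.13]{BW}. We write $\wh\Pi$ for the Aubert--Zelevinsky dual of $\Pi$. Bounding a representation and its dual simultaneously, as we do below, is an idea taken from \cite{CR}.

\begin{lemma}\label{ineq} Let $\Pi$ be an irreducible representation of $\GL_N(F_v)$, with Weil--Deligne representation $(V,X)$. Let $\nu$ be the semisimple operator on $V$ whose eigenvalues are the real exponents of the action of the Weil group. Then $e(\Pi)+e(\wh\Pi)\ge\tr(\nu^2)$.
\end{lemma}
\begin{proof} Choose signs so that $[\nu,X]=X$. Write $\nu=E+h/2$, where $h$ is the neutral element of an $\mathfrak{sl}_2$-triple through $X$ and $E$ commutes with the triple. Then $e(\Pi)=\tr(E^2)=\tr(\nu^2)-\tr(h^2)/4$.

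By \cite{MW1}, the monodromy operator of $\wh\Pi$ has the Jordan type of an operator $Y$ on $V$ with $[\nu,Y]=-Y$ and $[X,Y]=0$. Let $\mathrm{gr}_j$ be the graded pieces of the monodromy filtration of $Y$, of dimension $n_j$, and put $b=\sum_j n_jj^2/4$. Then $e(\wh\Pi)=\tr(\nu^2)-b$, so we must show $\tr(E^2)\ge b$.

The eigenvalues of $\mathrm{ad}(h)$ on the centralizer of $X$ are nonnegative. Hence $Y$ lowers the increasing filtration of $V$ by eigenvalues of $E$ by at least $1$. Let $t_j$ be the sum, with multiplicity, of the jumps of the induced filtration on $\mathrm{gr}_j$. For $j>0$, the isomorphism $Y^j:\mathrm{gr}_j\to\mathrm{gr}_{-j}$ gives $t_j-t_{-j}\ge jn_j$. Thus $\sum_j jt_j/2\ge b$. By Cauchy--Schwarz the left side is at most $(b\tr(E^2))^{1/2}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{minimal} for $v$ finite] We drop the index $v$. Let $\wh\psi$ be obtained from $\psi$ by exchanging the two copies of $\SL_2$. We use two known results.

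First, every $\sigma\in\Pi_\psi$ has the infinitesimal parameter (extended cuspidal support) of $\psi$, and either lies in $\Pi_{\phi_\psi}$ or has $e(\sigma)<e(\phi_\psi)$ \cite{Mo1}. The same holds for $\wh\psi$.

Second, the stable standard characters $\Theta^{st}_\phi$ form a basis of the stable virtual characters. Twisted transfer $T$ to $\GL_N$ sends $\Theta_\phi^{st}$ to the twisted character of the standard module of $\phi$, so $T$ is injective \cite[Section 2.2]{Art}, \cite[Chapter XI]{MW3}. Aubert duality preserves stability and commutes up to sign with $T$ and with ordinary endoscopic transfer \cite[Appendix A]{Xu2}; see also \cite[Appendix B]{AGIKMS}. By (A2) and Fourier inversion on the local component group, it therefore carries $\Pi_\psi$ to $\Pi_{\wh\psi}$.

Let $D\ne0$ be stable and supported on $\Pi_\psi$. It is enough to show that $\Theta^{st}_{\phi_\psi}$ has a nonzero coefficient in $D$. Suppose it does not. Among the $\phi$ that occur in $D$, choose one with $e(\phi)$ maximal. The members of $\Pi_\phi$ cannot cancel, so they lie in $\Pi_\psi$, and hence $e(\phi)<e(\phi_\psi)$.

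Now choose an irreducible $\Pi$ occurring in $T(D)$. It has the infinitesimal parameter of $\psi$, and $e(\Pi)<e(\phi_\psi)$. The same argument applied to the dual of $D$ gives $e(\wh\Pi)\le e(\phi_{\wh\psi})$. But $\nu$ is half the sum of the neutral elements of the two commuting copies of $\SL_2$ in $\psi$, so $e(\phi_\psi)+e(\phi_{\wh\psi})=\tr(\nu^2)$. This contradicts Lemma \ref{ineq}.
\end{proof}

\subsection{The real places} By \cite{AMR}, $\Pi_{\psi_v}$ is an Adams--Johnson packet. Its structure is as follows \cite{AJ}, \cite[Section 9]{Kot}. The discrete series $L$-packet with the same infinitesimal character is partitioned into nonempty sets $\Delta(\sigma)$, one for each $\sigma\in\Pi_{\psi_v}$. On regular elliptic elements, the character of $\sigma$ is $\pm\sum_{\delta\in\Delta(\sigma)}\delta$. The group $\cS_{\psi_v}$ embeds in the component group of the discrete series packet, and $\langle\cdot,\sigma\rangle$ is the restriction of $\langle\cdot,\delta\rangle$ for any $\delta\in\Delta(\sigma)$.

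Discrete series characters are linearly independent on the elliptic set, and a combination of them is stable there only if its coefficients are equal. This proves Proposition \ref{minimal} for $v$ real.

Call the pair $(H,\psi)$ \emph{pure} if $H=\Sp_{2a}\times\SO_{2b}$ is split, the $d_i$ are odd on the first factor, and the $d_i$ are even on the second. We allow $a=0$ or $b=0$. For a pure pair, $s_\psi=1$ and $\epsilon_\psi=1$.

\begin{lemma}\label{allchars} Suppose $\psi$ is regular and $v$ is real. If $H$ is symplectic or $(H,\psi)$ is pure, then every character of $\cS_\psi$ equals $\langle\cdot,\sigma\rangle$ for some $\sigma\in\Pi_{\psi_v}$. In the pure case, the characters that come from $\Pi_{\phi_{\psi_v}}$ are exactly those that are trivial on the orthogonal factor.
\end{lemma}
\begin{proof} By regularity $\cS_\psi$ embeds in $\cS_{\psi_v}$. A discrete series packet of $\Sp_{2a}(\R)$ realizes every character of its component group, which settles the symplectic case.

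On the orthogonal factor of a pure pair, $\psi_v$ is a sum of terms $\delta_j[m_j]$ with $\delta_j$ two-dimensional and $m_j$ even. The members of the packet correspond to the Levi subgroups $\prod U(p_j,m_j-p_j)$ with $\sum(p_j-m_j/2)=0$, and the $j$th generator of the component group pairs to $(-1)^{p_j-m_j/2}$. Taking $p_j-m_j/2\in\{0,\pm1\}$ gives every choice of signs with product $1$.

For the last claim we use (A3). On the orthogonal factor, $\phi_{\psi_v}$ has no bounded summand, so its component group is trivial. On the symplectic factor, its bounded part is the discrete parameter $\oplus\tau_{i,v}$, whose component group is $\cS_{\psi_v}$.
\end{proof}

\section{A generic cuspidal support}\label{sec:support}
In this section $n$ is arbitrary. For a regular parameter $\psi$, let $\phi_0$ be the sum of the $\tau_i$ with $d_i$ odd, and let $2m+1$ be its dimension. Put
\begin{equation}\label{tau}
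\tau_\psi=\bigotimes_i\ \bigotimes_{0\le j<(d_i-1)/2}\tau_i|\det|^{(d_i-1)/2-j},
\end{equation}
a cuspidal representation of a product $M_\psi$ of general linear groups.

\begin{theorem}\label{support} Suppose $\pi$ is of discrete type, with parameter $\psi$. There is a globally generic cuspidal representation $\pi_0$ of $\GSp_{2m}(\A)$, with parameter $\phi_0$, that has the following property. Whenever $\pi_v$ is unramified, the representation $\tau_\psi\otimes\pi_0$ of the Levi subgroup $M_\psi\times\GSp_{2m}$ is unramified at $v$, and its Satake parameter maps to $c(\pi_v)$.
\end{theorem}

\subsection{Residues} The residues in the next lemma are of a well-known kind; compare \cite{JLZ}.

\begin{lemma}\label{residue} Suppose $(H,\psi)$ is pure and regular. Let $\sigma$ be an irreducible subrepresentation of the discrete spectrum of $H$ with $\sigma_v\in\Pi_{\phi_{\psi_v}}$ for all $v$. Then $\sigma$ has cuspidal support $\tau_\psi\otimes\sigma_0$, where $\sigma_0$ is a cuspidal representation of $\Sp_{2m}(\A)$ with parameter $\phi_0$.
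\end{lemma}
\begin{proof} We treat the two factors of $H$ separately; on the orthogonal factor $\sigma_0$ is absent. By (A4), $\sigma_v$ is the Langlands quotient attached to $\tau_{\psi,v}\otimes\sigma_{0,v}$ for some $\sigma_{0,v}\in\Pi_{\phi_{0,v}}$. By (A1) and (A3), $\sigma_0=\otimes\sigma_{0,v}$ pairs trivially with $\cS_{\phi_0}$. So it is discrete, and it is cuspidal because it is tempered.

Order the factors of (\ref{tau}) by decreasing exponent, and write them as $\tau_a|\det|^{e_a}$. Let $E(\lambda)$ be the Eisenstein series induced from $(\otimes\tau_a)\otimes\sigma_0$, and put $\lambda_0=(e_a)$. A rank one intertwining operator for a root that vanishes at $\lambda_0$ is holomorphic there. Every other rank one operator is a product of local operators, holomorphic and nonzero at $\lambda_0$, and of quotients $L^S(z)/L^S(z+1)$. The numerators are
\[L^S(\lambda_a\pm\lambda_b,\tau_a\times\tau_b),\qquad L^S(2\lambda_a,\tau_a,\wedge^2),\qquad L^S(\lambda_a,\tau_a\times\phi_0),\]
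the last occurring only on the symplectic factor.

By purity all these arguments are positive integers at $\lambda_0$. So the quotients do not vanish, and they have simple poles exactly for the following roots, which we call polar: $\lambda_a-\lambda_b$ when $\tau_a=\tau_b$ and $e_a-e_b=1$, and $\lambda_a$ when $e_a$ is $1$ or $1/2$. The polar roots form a basis of the parameter space, and $\lambda_0$ is a combination of them with positive coefficients.

Multiply $E(\lambda)$ by the equations of the polar hyperplanes. The product is holomorphic at $\lambda_0$, because its constant terms are. In its value at $\lambda_0$, a Weyl element $u$ contributes to the constant term only if it makes all polar roots negative. Then $u\lambda_0$ is a combination of the simple roots with negative coefficients, so the value is square integrable by Langlands' criterion \cite[I.4.11]{MW2}. The element that inverts exactly the roots positive on $\lambda_0$ makes a nonzero contribution. No other element can cancel it, since the pairs $(\tau_a,e_a)$ are distinct and $e_a>0$.

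We obtain a nonzero semisimple quotient of the standard module, that is, a copy of $\sigma$ with the stated support. On the symplectic factor it is the only copy, by (A1). On the orthogonal factor all the $N_i$ are even, so $M_\psi$ and its outer conjugate are not conjugate. They give two orthogonal copies, which exhaust the multiplicity $m_\psi=2$.
\end{proof}

\subsection{The stable trace formula} Let $S$ consist of the real places and the places where $\pi$ is ramified. Let $H\in\mathcal C$ be unramified outside $S$. A \emph{datum} $c$ for $\wt H$ is a family of Satake parameters outside $S$, together with infinitesimal characters at the real places that are regular in the sense of section \ref{sec:local}.

Let $I^H_c$ be the character of $\wt H(F_S)$ on the vectors of the discrete spectrum that are spherical outside $S$ and have datum $c$. This is the whole $c$-part of the discrete part of the trace formula, because the terms coming from proper Levi subgroups have singular infinitesimal character. The elliptic endoscopic groups of $\wt H$ have the form $\wt H'$, with $H'$ an elliptic endoscopic group of $H$ \cite[Section 2]{Xu3}. Separating Hecke eigenvalues in the stable trace formula (\cite[Section 3.3]{Art}, \cite[Chapter X]{MW3}) gives
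\begin{equation}\label{STF}
I^H_c=\St^H_c+\sum_{H'\ne H}\iota(\wt H,\wt H')\sum_{c'\mapsto c}\Trans(\St^{H'}_{c'}),
\end{equation}
where $\St^H_c$ is stable and the $H'$ are unramified outside $S$. For split $H'$ we use the evident embedding of $L$-groups.

There are only finitely many discrete representations unramified outside $S$ with a given central character and a given parameter $\psi$. It follows by induction that the sums in (\ref{STF}) are finite, and that each term is a finite combination of irreducible characters.

Let $\res$ denote restriction from $\wt H(F_S)$ to $H(F_S)$. It preserves stability. It commutes with transfer up to a nonzero constant, since the transfer factors of $\wt H$ restrict to those of $H$ \cite[Section 3]{Xu1}. Put $\Theta_{\psi,x}=\otimes_{v\in S}\Theta_{\psi_v,x}$.

\begin{lemma}\label{expansion} Suppose $I^H_c$ or $\St^H_c$ is nonzero. Then $c$ lies over a unique regular discrete parameter $\psi$ of $H$, and there are numbers $a_x(c)$ with
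\[\res\St^H_c=a_1(c)\Theta_{\psi,1},\qquad \res I^H_c=\sum_{x\in\cS_\psi}a_x(c)\Theta_{\psi,x}.\]
Suppose moreover that $x\ne1$ corresponds to $(H',\psi')$ and that $a_x(c)\ne0$. Then $a_1(c')\ne0$ for some datum $c'\mapsto c$ of $\wt H'$ that lies over $\psi'$.
\end{lemma}
\begin{proof} We induct on $\dim H$. The parameter $\psi$ exists by (A1) or by induction, and it is unique by the Jacquet--Shalika theorem. A parameter obtained from an endoscopic group is discrete because it is regular.

By induction and (A2), each endoscopic term of (\ref{STF}) restricts to a multiple of $a_1(c')\Theta_{\psi,x}$, where $x\ne1$ corresponds to $(H',\psi')$. Collecting these terms defines $a_x(c)$ for $x\neq 1$. The character $\res I^H_c$ is supported on $\otimes_{v\in S}\Pi_{\psi_v}$ by (A1), since Arthur packets are preserved by conjugation by similitudes. Hence the stable character $\res\St_c^H$ is supported there too. Now apply Proposition \ref{minimal} at each place of $S$.
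\end{proof}

\begin{proof}[Proof of Theorem \ref{support}] Let $c$ be the datum of $\pi$. By Lemma \ref{expansion}, a member $\sigma$ of $\otimes_{v\in S}\Pi_{\psi_v}$ with $\langle\cdot,\sigma\rangle=\rho$ has multiplicity
\[\mu_c(\rho)=\sum_xa_x(c)\rho(xs_\psi)\]
in $\res I_c^{\Sp_{2n}}$. Every $\rho$ arises, by Lemma \ref{allchars}. So the numbers $\mu_c(\rho)$ are nonnegative and not all zero, and their average $a_{s_\psi}(c)$ is positive. The pair $(H,\psi')$ that corresponds to $s_\psi$ is pure. We conclude that there is a datum $c'\mapsto c$ for $\wt H$, lying over $\psi'$, with $a_1(c')\ne0$. (If $s_\psi=1$, then $c'=c$.)

The function $\mu_{c'}$ has average $a_1(c')$. Hence $I^H_{c'}\ne0$, by Lemma \ref{allchars} again. Take a discrete representation of $\wt H(\A)$ with datum $c'$, restrict its forms to $H(\A)$, and choose an irreducible constituent $\sigma$.

For $v\notin S$, the parameter of $\sigma_v$ is unramified, so $e(\sigma_v)$ is as large as its infinitesimal parameter allows. Thus $\sigma_v\in\Pi_{\phi_{\psi'_v}}$. By (A3) its character is trivial on the orthogonal factor, where $\phi_{\psi'_v}$ has no bounded summand. Since $\epsilon_{\psi'}=1$, the character $\rho=\prod_{v\in S}\langle\cdot,\sigma_v\rangle$ is also trivial on the orthogonal factor, and $\mu_{c'}(\rho)>0$.

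By Lemma \ref{allchars}, $\rho$ is the character of a member of $\otimes_{v\in S}\Pi_{\phi_{\psi'_v}}$. That member therefore occurs in the restriction of a discrete representation $\Pi$ of $\wt H(\A)$ with datum $c'$. As $L$-packets are preserved by similitudes, every local constituent of $\Pi|_H$ lies in $\Pi_{\phi_{\psi'_v}}$.

Constant terms commute with restriction of forms to $H(\A)$. So Lemma \ref{residue} shows that $\Pi$ has cuspidal support $\tau_\psi\otimes\pi_1$ on $M_\psi\times\GSp_{2m}$, where $\pi_1$ has parameter $\phi_0$. The dual of this Levi subgroup of $\wt H$ is also a Levi subgroup of $\GSpin_{2n+1}(\C)$. Thus $\pi_1$ has all the required properties, except perhaps genericity. (For tempered $\pi$ one may simply take $\pi_1=\pi$.)

By descent \cite{GRS2}, there is a globally generic cuspidal representation of $\Sp_{2m}(\A)$ with parameter $\phi_0$. It occurs in the restriction of a cuspidal representation $\pi_0$ of $\GSp_{2m}(\A)$ with the central character of $\pi_1$ \cite[Lemma 5.3]{Xu3}, and $\pi_0$ is globally generic. By \cite[Theorem 1.1]{Xu4}, the discrete representations with this parameter and central character all lie in the twists of one global $L$-packet by quadratic Hecke characters. After a twist, $\pi_0$ and $\pi_1$ lie in the same local packet at every place. The packet of a tempered unramified representation of $\GSp_{2m}(F_v)$ is a singleton, so $\pi_{0,v}\simeq\pi_{1,v}$ for $v\notin S$.
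\end{proof}

\section{The functional equation}\label{sec:FE}
In this section we prove Theorem \ref{MainThm}. All orthogonal groups are now split. Each half-spin representation $Spin^\pm$ of $\GSpin_{2n+2}(\C)$ restricts to $Spin$ on $\GSpin_{2n+1}(\C)$, and $Spin$ restricts to $Spin^+\oplus Spin^-$ on $\GSpin_{2n}(\C)$.

\subsection{The theta lift}
\begin{proposition}\label{theta} Suppose $\pi$ is of discrete type. There are a Levi subgroup $L$ of $\GSO_{2n+2}$ and a globally generic cuspidal representation $\sigma$ of $L(\A)$ with the following properties.
\begin{enumerate}
\item A twist $\sigma^u$ of $\sigma$ by a positive real character is tempered at every place.
\item If $\pi_v$ is unramified, then $\sigma^u_v$ is a constituent of a unitary unramified principal series, and the resulting parameter of $\sigma_v$ is conjugate in $\GSpin_{2n+2}(\C)$ to $c(\pi_v)$.
\item If $v$ is real, the Langlands parameter of $\sigma_v$ has standard representation $\phi_{\psi_v}\oplus1$ and similitude character $\omega_v$.
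\end{enumerate}
If $\pi$ is tempered, then either $L=\GSO_{2n+2}$ and $\sigma$ has parameter $\psi\boxplus1$, or $L=\GL_1\times\GSO_{2n}$ and $\sigma$ is pulled back from $\GSO_{2n}$.
\end{proposition}
\begin{proof} Let $\pi_0$ be as in Theorem \ref{support}. We take $\sigma=\tau_\psi\otimes\sigma_0$, with $\sigma_0$ on a Levi subgroup of $\GSO_{2m+2}$. If $m=0$, then $\sigma_0$ is the character of the torus $\GSO_2$ obtained from $\pi_0$ and the inclusion $\GSpin_1\subset\GSpin_2$.

Suppose $m\ge1$, and let $\theta_l$ be the similitude theta lift of $\pi_0$ to $\GSO_{2l}$. By \cite{GRS1}, $\theta_l=0$ for $l<m$, the lift $\theta_{m+1}$ is nonzero and generic, and $\theta_m$ is generic if it is nonzero. The first nonzero lift is cuspidal. The local lift to $\GSO_{2m+2}$ of an unramified representation is unramified, with parameter given by $\GSpin_{2m+1}\subset\GSpin_{2m+2}$ \cite[Section 3]{CG}.

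If $\theta_m=0$, let $\sigma_0$ be a generic constituent of $\theta_{m+1}$. Its Arthur parameter is $\phi_0\boxplus1$.

If $\theta_m\neq 0$, then the constant term of $\theta_{m+1}$ along $\GL_1\times\GSO_{2m}$ is a twist of $\theta_m$, by Rallis' tower property. Let $\sigma_0=\chi\otimes\sigma_1$ be a generic constituent of this constant term. By Howe duality, the local lift of $\pi_{0,v}$ is a subquotient of the representation induced from $\sigma_{0,v}$. If $\phi_1$ is the parameter of $\sigma_1$, we get $\chi\boxplus\chi^{-1}\boxplus\phi_1=\phi_0\boxplus1$. The summands of $\phi_0$ are self-dual and distinct, so $\chi=1$.

In both cases, (1) and (3) follow from (A1) and (A4), and (2) follows from Theorem \ref{support}.
\end{proof}

\subsection{Eisenstein series} Let $P=MN$ be a maximal parabolic subgroup of a split group $G$, and let $\xi$ be a globally generic cuspidal representation of $M(\A)$ that is tempered everywhere. Suppose the dual of $M$ acts on the dual nilradical by $r_1\oplus r_2$, where $r_j$ is the part of degree $j$ and $r_2$ may be zero. Let $I(s)=\otimes I_v(s)$ be the induced representation, with $s$ normalized by the fundamental weight $\varpi$ of $P$, and let $M(s)$ be the global intertwining operator. We use the following facts.

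\begin{itemize}
\item[(E1)] Shahidi \cite[Theorems 3.5 and 7.7]{Sha} defines local factors at all places such that $\Lambda(\xi,r_j,s)=\varepsilon(\xi,r_j,s)\Lambda(\xi,r_j^\vee,1-s)$. They are the Artin factors at the real places and for constituents of unitary unramified principal series. The local $L$-factors have no poles in $\re(s)>0$ \cite{HO}.
\item[(E2)] On vectors spherical outside a large finite set $S$,
\[M(s)=\frac{L^S(\xi,r_1,s)L^S(\xi,r_2,2s)}{L^S(\xi,r_1,1+s)L^S(\xi,r_2,1+2s)}\bigotimes_{v\in S}M_v(s),\]
and each $M_v(s)$ is holomorphic and nonzero for $\re(s)>0$.
\item[(E3)] The poles of $M(s)$ in $\re(s)>0$ are simple and lie on one horizontal line, which is the real axis if $\xi$ has trivial central character. The corresponding residues of the Eisenstein series are square integrable, and the residue of $M(s)$ computes their inner product. There are no such poles unless $P$ is self-associate \cite[IV.3]{MW2}.
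\end{itemize}

The denominator in (E2) converges absolutely for $\re(s)>0$. Consequently:
\begin{equation}\label{principle}
\parbox{0.82\textwidth}{If $L^S(\xi,r_2,s)$ has no zeros in $\re(s)\ge1$, then every pole of $\Lambda(\xi,r_1,s)$ in $\re(s)\ge\frac12$ is a pole of $M(s)$.}
\end{equation}

\begin{proposition}\label{pieces} Suppose $n\le6$, and let $r$ be an irreducible summand of the restriction of $Spin^+$ to the dual group of $L$. Then $\Lambda(\sigma^u,r,s)$ is one of the functions $\Lambda(\xi,r_1,s)$ above, and it has finitely many poles.
\end{proposition}
\begin{proof} Adding $6-n$ factors $\GL_1$ with trivial characters, we may regard $L$ as a Levi subgroup of $\GSO_{14}$. Consider the Levi subgroup of type $D_7$ in $E_8$. In the associated grading of the dual Lie algebra, the parts of positive degree are $\mathfrak g_1$, a half-spin representation of dimension $64$, and $\mathfrak g_2$, the standard representation of dimension $14$.

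The nontrivial element of the kernel of $\Spin_{14}\to\SO_{14}$ acts on $\mathfrak g_j$ by $(-1)^j$, so it equals $\varpi(-1)$. We obtain a central isogeny from $\GSpin_{14}(\C)$ to the dual Levi subgroup. Under it, $\mathfrak g_1$ becomes $Spin^+$ and $\mathfrak g_2$ becomes the twist of $Std$ by the similitude character. Let $M$ be the preimage of $L$ under the dual isogeny, and let $\xi$ be a generic constituent of the pullback of $\sigma^u$ to $M(\A)$.

The summand $r$ is the root space $\mathfrak g_\alpha$ of a relative root $\alpha$ of degree $1$. The only possible relative roots proportional to $\alpha$ are $\pm\alpha$ and $\pm2\alpha$. They define a Levi subgroup $G$ of $E_8$ in which $M$ is maximal, with $r_1=r$ and $r_2=\mathfrak g_{2\alpha}\subset\mathfrak g_2$.

Thus $L^S(\xi,r_2,s)$ is a product of standard $L$-functions of unitary cuspidal representations of general linear groups, and it has no zeros in $\re(s)\ge1$. By (\ref{principle}) and (E3), the poles of $\Lambda(\xi,r_1,s)$ in $\re(s)\ge\frac12$ lie on one horizontal line. They also have $\re(s)\le1$, so they are finite in number. The same holds for the contragredient, and (E1) finishes the proof.
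\end{proof}

\begin{lemma}\label{unique} Suppose two pairs of Euler products $(\Lambda_i,\Lambda_i^\vee)$ satisfy $\Lambda_i(s)=a_ib_i^s\Lambda_i^\vee(1-s)$. Suppose the pairs differ only in finitely many nonarchimedean factors, none of which has a pole in $\re(s)>0$. Then $\Lambda_1=\Lambda_2$.
\end{lemma}
\begin{proof} The divisor of $\Lambda_1/\Lambda_2$ lies in $\re(s)\le0$, and by the functional equations it lies in $\re(s)\ge1$. So the quotient has order at most one and has no zeros or poles. It tends to $1$ as $s\to+\infty$, so it equals $1$.
\end{proof}

\subsection{The infinite places} For nontempered $\pi$, the parameter of $\sigma_v$ at a real place differs from that of $\pi_v$. Let $V$ be its composite with $Spin^+$. Let $V'$ be the sum over $\eta\in\{\pm1\}^n/\pm1$ of the representations of $W_\R$ induced from $(z/\overline z)^{\eta\cdot w_v/2}$. The $L$-factor of $V'$ is (\ref{gamma}), and its $\varepsilon$-factor for the character $e^{2\pi ix}$ is $\prod_\eta i^{|\eta\cdot w_v|+1}$.

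\begin{lemma}\label{arch} The representations $V$ and $V'$ have the same $\gamma$-factor, and $L(V,s)/L(V',s)$ is a rational function.
\end{lemma}
\begin{proof} For a representation $U$ of $W_\R$ on which $z\in\C^\times$ acts by $z^\lambda\overline z^\mu$, put $y=e^{\pi i\lambda}U(j)$, so that $y^2=e^{2\pi i\lambda}$. The reflection formula, applied to each irreducible summand, gives
\[\gamma(U,s)^{-1}=\det(1+e^{\pi is}y)\prod_x\tfrac12e^{-\pi i(s+x)/2}\Gamma_\C(s+x),\]
where $x$ runs over the eigenvalues of $\lambda$. Also $L(U,s)$ is a rational function times $\prod\Gamma_\R(s+t)$, where $e^{\pi it}$ runs over the eigenvalues of $y$.

On both $V$ and $V'$, the eigenvalues of $\lambda$ are the $2^n$ numbers $\eta\cdot w_v/2$. These are congruent modulo $\Z$, so $y^2$ is the same scalar on both. Since $y$ has trace zero on $V'$, it remains to show that it has trace zero on $V$.

Regard $y$ as an element of $\GSpin_{2n+2}(\C)$. Its image in $\SO_{2n+2}(\C)$ is the involution attached to $\phi_{\psi_v}\oplus1$, which has the eigenvalue $1$. By regularity, $\phi_{\psi_v}$ contains either an irreducible two-dimensional summand or two characters $\chi$ and $\chi|\cdot|$. So $-1$ is an eigenvalue too. Choose anisotropic eigenvectors $f_+$ and $f_-$ for these two eigenvalues. In the Clifford algebra, $f_+f_-$ conjugates $y$ to $-y$. Hence $\tr Spin^+(y)=0$.
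\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}] Decompose $Spin^+$ into irreducible summands $r$ for the dual group of $L$. The twist from $\sigma^u$ to $\sigma$ shifts the $L$-function of $r$ by a real number $e_r$. For every finite $v$, define
\[L(\pi_v,Spin,s)=\prod_rL(\sigma^u_v,r,s+e_r),\qquad L(\pi_v^\vee,Spin,s)=\prod_rL(\sigma^u_v,r^\vee,s-e_r).\]
By Proposition \ref{theta} and (E1), these are the usual factors wherever $\pi_v$ is unramified.

By Proposition \ref{pieces} and (E1), the function $\prod_r\Lambda(\sigma^u,r,s+e_r)$ has finitely many poles and satisfies a functional equation. By Lemma \ref{arch}, both properties persist when the archimedean $L$- and $\varepsilon$-factors of $V$ are replaced by those of $V'$. In level one over $\Q$, all the finite $\varepsilon$-factors are $1$.
\end{proof}

If $\pi$ is tempered, then every $e_r$ is zero. Moreover $V$ and $V'$ are then bounded, so their $L$-factors are equal because their $\gamma$-factors are.

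\section{The poles}\label{sec:poles}
In this section and the next, $\pi$ is tempered, $\omega=1$, and $4\le n\le6$. By Proposition \ref{theta}, we may regard $\sigma$ as a generic cuspidal representation of $\PGSO_{2l}(\A)$, with
\begin{equation}\label{dichotomy}
\Lambda(\pi,Spin,s)=\begin{cases}\Lambda(\sigma,Spin^+,s)&\text{if } l=n+1,\\ \Lambda(\sigma,Spin^+,s)\Lambda(\sigma,Spin^-,s)&\text{if } l=n.\end{cases}
\end{equation}
For $l=5,6,7$, let $G$ be the split adjoint group of type $E_{l+1}$ and $M$ its Levi subgroup of type $D_l$. We pull $\sigma$ back to $M$ so that $r_1$ is a chosen half-spin representation. By Lemma \ref{unique}, the change of ambient group does not affect the completed $L$-function. We have
\begin{equation}\label{r2}
\Lambda(\sigma,r_2,s)=1,\qquad \Lambda_F(s),\qquad \Lambda_F(s)\prod_i\Lambda(\tau_i,s)
\end{equation}
for $l=5,6,7$ respectively, where $\Lambda_F$ is the completed zeta function of $F$. The last identity holds place by place, by \cite{CKPSS}, and no $\tau_i$ in it is the trivial character. In particular (\ref{principle}) applies, and $\Lambda(\sigma,r_2,s)$ has a simple pole at $s=1$ when $l\ge6$.

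\subsection{An auxiliary place}
\begin{lemma}\label{place} Suppose $n=5$ or $6$. For infinitely many $v$, the eigenvalues $1,\alpha_1^{\pm1},\dots,\alpha_n^{\pm1}$ of $Std(c(\pi_v))$ are distinct and $Spin(c(\pi_v))$ does not have the eigenvalue $1$.
\end{lemma}
\begin{proof} Let $w$ be the infinitesimal character of $\pi$ at a real place. The central element $-1$ acts there by $(-1)^{\sum w_i-n(n+1)/2}$. Since $\omega=1$ and $n(n+1)/2$ is odd, every $\eta\cdot w$ is odd.

By (A4) there is an $\ell$-adic representation whose Frobenius elements have the eigenvalues of $Std(c(\pi_v))$. Let $\mathcal G$ be the Zariski closure of its image. Every element of $\mathcal G$ has characteristic polynomial of the form $(X-1)\prod(X-\alpha_i)(X-\alpha_i^{-1})$. Let $f$ be the product of the discriminant of this polynomial with $\prod_\eta(1-\prod_i\alpha_i^{\eta_i})$. This is a polynomial in the coefficients, and so is a regular function on $\mathcal G$.

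By Sen's theorem \cite{Sen}, after extension of scalars $\mathcal G$ contains a Hodge--Tate cocharacter, with weights $0,\pm w_i$. These weights are distinct and no $\eta\cdot w$ is zero, so $f\ne0$. By Chebotarev's theorem, $f$ is nonzero at infinitely many Frobenius elements. The numbers $\prod\alpha_i^{\eta_i}$ are the squares of the eigenvalues of $Spin(c(\pi_v))$, and the lemma follows.
\end{proof}

\subsection{Holomorphy}
\begin{proposition}\label{entire} If $l\ge5$, each factor on the right of (\ref{dichotomy}) is entire.
\end{proposition}
\begin{proof} By (E1), it suffices to exclude a pole $s_0$ with $\re(s_0)\ge\frac12$, for both half-spin representations. Such a pole is a pole of $M(s)$. For $l=5$ the parabolic is not self-associate, so there is none.

Suppose $l=6$ or $7$. Then $s_0$ is real. It is not $\frac12$, since $L^S(\sigma,r_2,2s)$ already has a pole there and the poles of $M(s)$ are simple. So $s_0>\frac12$.

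Choose $v\notin S$ as in Lemma \ref{place}, and let $t$ be the Satake parameter of $\sigma_v$. It is a compact element of the simply connected dual group of $G$. The residue at $s_0$ is square integrable, so the spherical representation of $G(F_v)$ with parameter $t\,q_v^{-s_0\varpi}$ is unitary. Let $\Phi$ be the root system of the centralizer of $t$. By Barbasch and Moy \cite{BM}, the spherical representation with real parameter $s_0\varpi$ is then unitary for each simple factor of the split group dual to that centralizer.

The eigenvalues in Lemma \ref{place} are distinct, so $\Phi$ has no root of degree $0$. Hence its simple roots have degree at least $1$, while all its roots have degree at most $2$. Every component of $\Phi$ therefore has type $A_1$, or has type $A_2$ with both simple roots of degree $1$. But $r_1(t)$ does not have the eigenvalue $1$, so $\Phi$ has no root of degree $1$. On the other hand $r_2(t)$ does have the eigenvalue $1$, by (\ref{r2}).

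Thus $\Phi$ has a component $A_1$ whose root takes the value $2s_0$ on $s_0\varpi$. The spherical complementary series in type $A_1$ ends where the root takes the value $1$. This forces $s_0\le\frac12$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{PoleThm}] Proposition \ref{entire} gives part (1), and it shows that in part (2) poles can occur only if $l=4$.

Suppose $l=4$. As in \cite{CG}, triality gives generic cuspidal representations $\sigma_\pm$ of $\PGSO_8(\A)$ with $L^S(\sigma,Spin^\pm,s)=L^S(\sigma_\pm,Std,s)$. Their Arthur parameters $\phi_\pm$ are sums of distinct unitary cuspidal representations. So the only possible pole of $\Lambda(\sigma,Spin^\pm,s)$ in $\re(s)\ge\frac12$ is a simple one at $s=1$, and it occurs exactly when $\phi_\pm$ contains the trivial character.

Suppose $\phi_+$ does. By \cite{GRS1}, $\sigma_+$ has a nonzero generic cuspidal theta lift to $\PGSp_6$. Let $\pi'$ be a generic constituent of it. At almost all places, the three eight-dimensional representations send $c(\sigma_{+,v})$ to $1\oplus Std(c(\pi'_v))$, $Spin(c(\pi'_v))$ and $Spin(c(\pi'_v))$. This gives the identity in the theorem.

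It also shows that $\phi_-$ is the parameter of $\sigma$, so that $\psi=1\boxplus\phi_-$. As $\psi$ is discrete, $\phi_-$ does not contain the trivial character, and the pole of $\Lambda(\pi,Spin,s)$ at $s=1$ is simple. The case in which $\phi_-$ contains the trivial character is symmetric. The functional equation takes care of $\re(s)\le\frac12$.

Conversely, if $\pi'$ exists then $L^S(\pi,Spin,s)=\zeta_F^S(s)L^S(\pi',Std,s)L^S(\pi',Spin,s)$. The last two factors are products of standard $L$-functions of unitary cuspidal representations \cite{CKPSS, CG}. They do not vanish at $s=1$, so there is a pole.
\end{proof}

\section{The central value}\label{sec:center}
In this section we prove Theorem \ref{PosThm}. If $l=5$, the two half-spin representations are dual to each other. By Lemma \ref{unique}, the two factors in (\ref{dichotomy}) are then complex conjugate for real $s$, and we are done.

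Assume from now on that $l=6$ or $7$. It is enough to show that $\Lambda(\sigma,r_1,\frac12)\ge0$. The unramified and archimedean parameters of $\sigma$ are bounded and become self-dual under $r_1$ and $r_2$. So Lemma \ref{unique} shows that $\Lambda(\sigma,r_j,s)=\Lambda(\sigma,r_j^\vee,s)$, and that this function is real for real $s$. It has no zeros or poles for $s>1$, and so it is positive there.

\subsection{The normalized operator} Let $u_0$ be a representative of the nontrivial element of the relative Weyl group of $M$ that preserves a pinning of $M$. It acts on $\PGSO_{2l}$ trivially if $l=6$, and by the outer automorphism $\vartheta$ if $l=7$.

When $l=7$ we may assume that the space of $\sigma$ is $\vartheta$-stable. Indeed, by the conservation relation \cite{SZ}, a local theta lift from $\GSp_{12}$ to $\GO_{14}$ is not isomorphic to its twist by the sign character of $\GO_{14}/\GSO_{14}$. So it remains irreducible on $\GSO_{14}$, and $\sigma^\vartheta\simeq\sigma$. In the $\sigma$-isotypic cuspidal space, the orthogonal complement of the nongeneric forms is then a $\vartheta$-stable generic copy of $\sigma$.

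We may now regard $M(s):I(s)\to I(-s)$ as an operator on a fixed space, and it is Hermitian for real $s$. Write $M(s)=m(s)N(s)$, where
\begin{equation}\label{m}
m(s)=\prod_{j=1}^2\frac{\Lambda(\sigma,r_j,js)}{\varepsilon(\sigma,r_j,js)\Lambda(\sigma,r_j,1+js)}=\prod_{j=1}^2\frac{\Lambda(\sigma,r_j,1-js)}{\Lambda(\sigma,r_j,1+js)}.
\end{equation}
Then $N(s)=\otimes N_v(s)$ is the normalized operator of \cite[Theorem 7.9]{Sha}. It is holomorphic and nonzero for $\re(s)\ge0$, and Hermitian for real $s$.

\begin{lemma}\label{Nzero} The operator $N(0)$ is the identity.
\end{lemma}
\begin{proof} We first show that each $N_v(0)$ is a scalar. Realize $\sigma_v$ in a representation induced from a generic discrete series $\delta$ of a Levi subgroup $M_1\subset M$. Then $L(\sigma_v,r_2,s)=\prod_\beta L(\delta,r_\beta,s)$, where $\beta$ runs over the relative roots of $M_1$ of degree $2$.

By (\ref{r2}), some $L(\delta,r_\beta,s)$ has a pole at $s=0$. For every such $\beta$, the corresponding rank one Plancherel measure vanishes at $\delta$ \cite[Corollary 3.6]{Sha}. By the theory of the $R$-group \cite{KnS, Sil}, the reflection in $\beta$ fixes $\delta$, and its normalized operator on the representation of $G(F_v)$ induced from $\delta$ is a scalar.

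We claim that a product $u$ of such reflections sends $\varpi$ to $-\varpi$. If $\beta$ is proportional to $\varpi$, one reflection suffices, and this is always the case for $l=6$. Otherwise $l=7$. The absolute roots of degree $2$ are then $\varpi/2\pm e_i$, where $\varpi/2,e_1,\dots,e_7$ are orthonormal. In this case $L(\delta,r_\beta,s)$ is the standard $L$-factor of a discrete series of a block $\GL_a$ of $M_1$. It has a pole at $0$ only if $a=1$ and the character is trivial. Then both $\varpi/2+e_i$ and $\varpi/2-e_i$ give poles. These two roots are orthogonal and have sum $\varpi$, which proves the claim.

The element $u$ is the product of $u_0$ and an element of the Weyl group of $M$. Since normalized operators are multiplicative, $N_v(0)$ is induced from an $M(F_v)$-endomorphism of $\sigma_v$. It is thus a scalar.

Let $\kappa$ be the order of the pole of $L^S(\sigma,r_1,1+s)L^S(\sigma,r_2,1+2s)$ at $s=0$. By (\ref{m}), $m(0)=(-1)^\kappa$, so $M(0)$ is a scalar too. The Whittaker coefficient of the Eisenstein series $E(f,s)$ is the inverse of this product of $L$-functions times finitely many Jacquet integrals. These integrals are entire, and they are nonzero at $s=0$ for suitable $f$. Comparing leading terms in $E(f,s)=E(M(s)f,-s)$ gives $M(0)=(-1)^\kappa$. Hence $N(0)=1$.
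\end{proof}

\subsection{Positivity}
\begin{proof}[Proof of Theorem \ref{PosThm}] For $s>0$, the standard module $I_v(s)$ is irreducible whenever the factors $L(\sigma_v,r_j^\vee,1-js)$ are finite. This is the standard module theorem; see \cite{Vog}, \cite{CS}, \cite{HM} and \cite{HO}. By (E1) it applies for $0<s<\frac12$.

So $N(s)$ is Hermitian and invertible for $0\le s<\frac12$ on each isotypic subspace for a maximal compact subgroup of $G(\A)$, and these subspaces are finite dimensional. By Lemma \ref{Nzero} and continuity, the nonzero operator $N(\frac12)$ is positive semidefinite.

By (E3), the residue of $M(s)$ at $s=\frac12$ is positive semidefinite as well. Therefore
\[0\le\Res_{s=1/2}m(s)=\Lambda(\sigma,r_1,\tfrac12)\cdot\frac{\Res_{s=1}\Lambda(\sigma,r_2,s)}{2\,\varepsilon(\sigma,r_2,1)\,\Lambda(\sigma,r_1,\frac32)\,\Lambda(\sigma,r_2,2)}.\]
The residue and the two $L$-values in the fraction are positive. The number $\varepsilon(\sigma,r_2,1)$ is a positive multiple of the root number of $\Lambda(\sigma,r_2,s)$. For $l=6$ this root number is that of $\Lambda_F$, which is $1$. For $l=7$ it is $1$ by Lapid's theorem \cite{Lap}: the standard root number of a generic representation of a split group $\SO_{2l}(F_v)$ is the value of its central character at $-1$. Hence $\Lambda(\sigma,r_1,\frac12)\ge0$, and the theorem follows from (\ref{dichotomy}).
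\end{proof}

\begin{thebibliography}{99}
\bibitem{AJ} J. Adams and J. Johnson, Endoscopic groups and packets of non-tempered representations, \emph{Compositio Math.} 64 (1987).
\bibitem{And} A. N. Andrianov, Euler products corresponding to Siegel modular forms of genus 2, \emph{Russian Math. Surveys} 29 (1974).
\bibitem{AMR} N. Arancibia, C. M{\oe}glin and D. Renard, Paquets d'Arthur des groupes classiques et unitaires, \emph{Ann. Fac. Sci. Toulouse Math.} 27 (2018).
\bibitem{Art} J. Arthur, \emph{The endoscopic classification of representations}, AMS Colloq. Publ. 61, 2013.
\bibitem{AGIKMS} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez and S. W. Shin, Local intertwining relations and co-tempered $A$-packets of classical groups, arXiv:2410.13504.
\bibitem{BM} D. Barbasch and A. Moy, Reduction to real infinitesimal character in affine Hecke algebras, \emph{J. Amer. Math. Soc.} 6 (1993).
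\bibitem{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty and R. Taylor, Potential automorphy and change of weight, \emph{Ann. of Math.} 179 (2014).
\bibitem{BD} S. B\"ocherer and S. Das, On fundamental Fourier coefficients of Siegel modular forms, \emph{J. Inst. Math. Jussieu} 21 (2022).
\bibitem{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., AMS, 2000.
\bibitem{BG} D. Bump and D. Ginzburg, Spin $L$-functions on $GSp_8$ and $GSp_{10}$, \emph{Trans. Amer. Math. Soc.} 352 (2000).
\bibitem{Car} A. Caraiani, Local-global compatibility and the action of monodromy on nearby cycles, \emph{Duke Math. J.} 161 (2012).
\bibitem{CS} W. Casselman and F. Shahidi, On irreducibility of standard modules for generic representations, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 31 (1998).
\bibitem{CG} G. Chenevier and W. T. Gan, Triality and functoriality, arXiv:2510.21169.
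\bibitem{Clo} L. Clozel, Motifs et formes automorphes, in \emph{Automorphic forms, Shimura varieties, and $L$-functions I}, Academic Press, 1990.
\bibitem{CKPSS} J. Cogdell, H. Kim, I. Piatetski-Shapiro and F. Shahidi, Functoriality for the classical groups, \emph{Publ. Math. IH\'ES} 99 (2004).
\bibitem{CR} C. Cunningham and M. Ray, Proof of Vogan's conjecture on Arthur packets for $\GL_n$ over $p$-adic fields, preprint, 2023.
\bibitem{GS} W. T. Gan and G. Savin, The local Langlands conjecture for $G_2$, arXiv:2209.07346.
\bibitem{GRS1} D. Ginzburg, S. Rallis and D. Soudry, Periods, poles of $L$-functions and symplectic-orthogonal theta lifts, \emph{J. Reine Angew. Math.} 487 (1997).
\bibitem{GRS2} D. Ginzburg, S. Rallis and D. Soudry, \emph{The descent map from automorphic representations of $\GL(n)$ to classical groups}, World Scientific, 2011.
\bibitem{HD} C. Halleck-Dub\'e, The weighted fundamental lemma for non-split groups, arXiv:2611.26750.
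\bibitem{HM} V. Heiermann and G. Mui\'c, On the standard modules conjecture, \emph{Math. Z.} 255 (2007).
\bibitem{HO} V. Heiermann and E. Opdam, On the tempered $L$-functions conjecture, \emph{Amer. J. Math.} 135 (2013).
\bibitem{JLZ} D. Jiang, B. Liu and L. Zhang, Poles of certain residual Eisenstein series of classical groups, \emph{Pacific J. Math.} 264 (2013).
\bibitem{KiS} H. Kim and F. Shahidi, Symmetric cube $L$-functions for $\GL_2$ are entire, \emph{Ann. of Math.} 150 (1999).
\bibitem{KnS} A. Knapp and E. Stein, Intertwining operators for semisimple groups II, \emph{Invent. Math.} 60 (1980).
\bibitem{Kot} R. Kottwitz, Shimura varieties and $\lambda$-adic representations, in \emph{Automorphic forms, Shimura varieties, and $L$-functions I}, Academic Press, 1990.
\bibitem{KrS} A. Kret and S. W. Shin, Galois representations for general symplectic groups, \emph{J. Eur. Math. Soc.} 25 (2023).
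\bibitem{Lan} R. P. Langlands, \emph{Euler products}, Yale University Press, 1971.
\bibitem{Lap} E. Lapid, On the root number of representations of orthogonal type, \emph{Compos. Math.} 140 (2004).
\bibitem{LR} E. Lapid and S. Rallis, On the nonnegativity of $L(\frac12,\pi)$ for $\SO_{2n+1}$, \emph{Ann. of Math.} 157 (2003).
\bibitem{Mo1} C. M{\oe}glin, Comparaison des param\`etres de Langlands et des exposants \`a l'int\'erieur d'un paquet d'Arthur, \emph{J. Lie Theory} 19 (2009).
\bibitem{Mo2} C. M{\oe}glin, Multiplicit\'e 1 dans les paquets d'Arthur aux places $p$-adiques, in \emph{On certain $L$-functions}, Clay Math. Proc. 13, 2011.
\bibitem{MW1} C. M{\oe}glin and J.-L. Waldspurger, Sur l'involution de Zelevinski, \emph{J. Reine Angew. Math.} 372 (1986).
\bibitem{MW2} C. M{\oe}glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge University Press, 1995.
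\bibitem{MW3} C. M{\oe}glin and J.-L. Waldspurger, \emph{Stabilisation de la formule des traces tordue}, Progr. Math. 316--317, 2016.
\bibitem{Pol} A. Pollack, The Spin $L$-function on $\GSp_6$ for Siegel modular forms, \emph{Compos. Math.} 153 (2017); arXiv:1506.03406.
\bibitem{Sen} S. Sen, Lie algebras of Galois groups arising from Hodge--Tate modules, \emph{Ann. of Math.} 97 (1973).
\bibitem{Sha} F. Shahidi, A proof of Langlands' conjecture on Plancherel measures; complementary series for $p$-adic groups, \emph{Ann. of Math.} 132 (1990).
\bibitem{Sil} A. Silberger, The Knapp--Stein dimension theorem for $p$-adic groups, \emph{Proc. Amer. Math. Soc.} 68 (1978).
\bibitem{SZ} B. Sun and C.-B. Zhu, Conservation relations for local theta correspondence, \emph{J. Amer. Math. Soc.} 28 (2015).
\bibitem{Tai} O. Ta\"ibi, The Euler characteristic of $\ell$-adic local systems on $\mathcal A_n$, arXiv:2510.00656.
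\bibitem{Vog} D. Vogan, Gelfand--Kirillov dimension for Harish-Chandra modules, \emph{Invent. Math.} 48 (1978).
\bibitem{Xu1} B. Xu, On a lifting problem of $L$-packets, \emph{Compos. Math.} 152 (2016).
\bibitem{Xu2} B. Xu, On M{\oe}glin's parametrization of Arthur packets for $p$-adic quasisplit $Sp(N)$ and $SO(N)$, \emph{Canad. J. Math.} 69 (2017).
\bibitem{Xu3} B. Xu, $L$-packets of quasisplit $GSp(2n)$ and $GO(2n)$, \emph{Math. Ann.} 370 (2018).
\bibitem{Xu4} B. Xu, Global $L$-packets of quasisplit $GSp(2n)$ and $GO(2n)$, arXiv:2103.15300.
\end{thebibliography}
\end{document}
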